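\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Hh}{\mathbb H}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mck}{\mathcal K}
\newcommand{\mcn}{\mathcal N}
\newcommand{\mcr}{\mathcal R}
\newcommand{\mcy}{\mathcal Y}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
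\numberwithin{equation}{section}

\begin{document}
\title[Density of Ancient Yamabe Flows]{Density of Ancient Yamabe Flows\\ among Metrics of Nonnegative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every time slice of an ancient Yamabe flow on a closed manifold has nonnegative scalar curvature. We prove that, in every dimension $n\ge3$, the time slices satisfy no further closed condition: each metric of nonnegative scalar curvature is a $C^\infty$ limit of time slices of ancient Yamabe flows in its own conformal class.

In the round conformal class of $\Ss^n$, the approximating flows can be chosen to have bounded Yamabe quotient and to split, backward in time, into finitely many bubbles at distinct points. In particular, these multi-bubble flows are dense in the space of all ancient flows in that class, with no assumption on symmetry, curvature, or energy.

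The proof uses a hierarchy of bubbles attached to bubbles. After homogenization, passing from one generation to the next is a step of the implicit Euler scheme for a scalar conservation law, and the shock of this law makes the whole hierarchy disappear at once. On the sphere, we also construct multi-bubble ancient flows with estimates independent of the number of bubbles.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Ancient solutions, rigidity, and flexibility}
A parabolic equation can rarely be solved backward in time, so solutions that exist for all negative times are expected to be special. We examine this expectation for the Yamabe flow
\be\label{YF}
\partial_sg=-R_g\,g
\ee
on a closed connected manifold $M$ of dimension $n$. A solution is \emph{ancient} if it is smooth on $M\times(-\infty,0]$.

One restriction is immediate. Since $\partial_sR_g=(n-1)\Delta_gR_g+R_g^2$, a flow starting at time $s_0$ satisfies $R_g\ge-(s-s_0)^{-1}$. Hence every ancient flow satisfies
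\be\label{Rpos}
R_{g(s)}\ge0 .
\ee
In dimension two, much more is true. Daskalopoulos, Hamilton, and Sesum \cite{DHS} showed that an ancient flow on $\Ss^2$ is a shrinking sphere or a King--Rosenau solution, so the time slices form a finite-dimensional family.

For $n\ge3$, the round conformal class contains further examples. Rotationally symmetric ones were found by King \cite{King}, by Daskalopoulos, del Pino, King, and Sesum \cite{DDKS}, and by Daskalopoulos, del Pino, and Sesum \cite{DDS}, who suggested that a classification might be impossible. Chen, Kim, and Musso \cite{CKM1} then constructed flows that concentrate at the vertices of coaxial polygons and have continuous moduli. To describe these flows, let
\[
\mcy(g):=\Vol_g(M)^{-\frac{n-2}n}\int_MR_g\,dv_g
\]
be the Yamabe quotient, which is nonincreasing along \eqref{YF}. We call an ancient flow in the round conformal class a \emph{multi-bubble flow with $N$ bubbles} if there are distinct points $z_1,\dots,z_N\in\Ss^n$ such that
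\be\label{multi}
\mcy(g(s))\to N^{2/n}\mcy(g_{\Ss^n})\quad\text{and}\quad
\frac{dv_{g(s)}}{\Vol_{g(s)}(\Ss^n)}\rightharpoonup\frac1N\sum_{j=1}^N\delta_{z_j}\qquad\text{as }s\to-\infty .
\ee
In \cite{CKM2}, the same authors proved soliton resolution for ancient flows in this class with bounded Yamabe quotient. They also determined the concentration rates under a separation condition and constructed multi-bubble flows for arbitrary distinct points $z_1,\dots,z_N$, $N\ge2$.

These results describe the limit $s\to-\infty$ for a fixed number of bubbles. They leave two basic questions open. Does being ancient restrict the shape of a time slice beyond \eqref{Rpos}? How large a part of the space of all ancient flows do the multi-bubble flows occupy? We answer both questions by determining the closures of the relevant sets.

\subsection{Main geometric result}
\begin{theorem}[Main geometric result]\label{thm:geo}
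Let $(M,g_*)$ be a closed connected Riemannian manifold of dimension $n\ge3$.
\begin{enumerate}
\item[(i)] There exist ancient Yamabe flows $g_k(s)$ in the conformal class of $g_*$ such that
\[
g_k(0)\to g_*\quad\text{in }C^\infty(M)
\]
if and only if $R_{g_*}\ge0$.
\item[(ii)] Suppose that $M=\Ss^n$, that $g_*$ is conformal to the round metric, and that $R_{g_*}\ge0$. Then each $g_k$ can be chosen to be a multi-bubble flow with $N_k$ bubbles, where $N_k\to\infty$.
\end{enumerate}
\end{theorem}

Thus a closed condition on metrics that holds along all ancient flows already holds for all metrics of nonnegative scalar curvature. In particular, ancient Yamabe flows obey no curvature pinching inequality and no time-independent differential Harnack inequality other than consequences of \eqref{Rpos}. In the round conformal class, this remains true among flows with bounded Yamabe quotient.

\begin{corollary}\label{cor}
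Let $n\ge3$.
\begin{enumerate}
\item[(i)] Every Yamabe flow on $M\times[s_0,0]$ with nonnegative scalar curvature is a smooth limit of restrictions of ancient flows.
\item[(ii)] Equip the space of all ancient flows in the round conformal class of $\Ss^n$ with the topology of $C^\infty_{\rm loc}(\Ss^n\times(-\infty,0])$. The multi-bubble flows are dense in this space, whereas the flows with bounded Yamabe quotient form a meager subset.
\end{enumerate}
\end{corollary}

For example, the Type I flows of \cite{King,DDKS} and the quadratic flow on $\Ss^4$ in \cite[Appendix B]{CKM1} are limits of multi-bubble flows. Theorem \ref{thm:geo} describes the closure of the set of time slices, not the set itself. Outside the round conformal class, we do not prove that the approximating flows have bounded Yamabe quotient.

\subsection{Parabolic formulation and main analytic result}
Fix a metric $g_0$ on $M$ with $R_{g_0}>0$, and set
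\[
p:=\frac{n+2}{n-2},\qquad \kappa:=\frac1{p-1},\qquad p':=p\kappa=1+\kappa,\qquad L:=\Delta_{g_0}-\frac{n-2}{4(n-1)}R_{g_0}.
\]
For $g=u^{4/(n-2)}g_0$ and $t=p(n-1)s$, equation \eqref{YF} becomes
\be\label{FD}
\partial_tu^p=Lu .
\ee
Metrics of positive scalar curvature correspond to the set
\[
X:=\{u\in C^\infty(M):u>0,\ Lu<0\}.
\]
If $u$ solves \eqref{FD}, then so does $\theta^{-\kappa}u(\cdot,t_0+\theta t)$ for $\theta>0$ and $t_0\in\R$.

A \emph{profile} is a nonincreasing function $q:\R\to[0,\infty)$ that vanishes for large $t$ and satisfies $q(t)=o(|t|^\kappa)$ as $t\to-\infty$. Given a profile $q$ and $0\le f\in C^0(M)$, we consider
\be\label{forced}
\partial_tF^p=LF+q(t)f(x)\quad\text{in }M\times\R .
\ee
By Lemma \ref{lem:F} below, there is exactly one solution $F=F[f,q]$ with $\|F(t)\|_\infty=o(|t|^\kappa)$ as $t\to-\infty$. It is nonincreasing in $t$ and becomes extinct at a time $T[f,q]$. After the source has stopped, and until $T[f,q]$, it is a smooth Yamabe flow.

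\begin{theorem}[Main analytic result]\label{thm:an}
Let $q\not\equiv0$ be a profile that vanishes on $(0,\infty)$. For every $u_*\in X$, there exist $0\le f_k\in C^0(M)$, times $1<t_k<T[f_k,q]$, and positive numbers $\theta_k\to0$ such that
\[
\theta_k^{-\kappa}F[f_k,q](\cdot,t_k)\to u_*\quad\text{in }C^\infty(M).
\]
\end{theorem}

After rescaling, these solutions evolve without a source for a time longer than $\theta_k^{-1}$ before they arrive near $u_*$. The freedom to choose $q$ is what allows us to replace the source by genuine ancient flows.

\subsection{Strategy of the proof and earlier work}
\leavevmode\par
\medskip\noindent\textbf{(1) Bubbles as reservoirs.}
A bubble of small scale $\ell$ shrinks during a time of order one and releases a mass $\int u^p\asymp\ell^{(n-2)/2}$ to its surroundings. An array of about $\ell^{-(n-2)/2}$ bubbles therefore acts as a source in \eqref{forced}. This is a critical scaling of the kind studied by Cioranescu and Murat \cite{CM}; a static geometric counterpart appears in \cite{BS}. If the bubbles are themselves fed by a source with profile $q$, they pass it on with the delayed profile $Q$ given by $\lambda(Q^p)'=q-Q$.

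\medskip\noindent\textbf{(2) Shock formation across the generations.}
Iterating the map $q\mapsto Q$ is the implicit Euler scheme, as in \cite{Cr}, for the conservation law $\partial_\Lambda Q+\partial_tQ^p=0$, where $\Lambda$ measures depth in the hierarchy. Larger values are delayed more, and every profile steepens to a jump down to zero. A source that is constant and then stops abruptly holds $u_*$ fixed and then releases it. We prove what is needed directly, using the barriers behind the Hopf--Lax formula.

\medskip\noindent\textbf{(3) Estimates independent of the number of bubbles.}
On the sphere, the last generation consists of many copies of one two-bubble ancient flow. We must construct an ancient flow near this configuration with constants that do not depend on the number of copies. As in \cite{CKM2}, we regard the bubble parameters as points of hyperbolic space, impose the orthogonality conditions on the $p$-th power of the solution, and use a topological argument on finite time intervals. The uniformity comes from a truncated energy attached to each bubble separately. To identify the copies in the limit, we use a cone argument of the type familiar from inertial manifolds \cite{FST}.

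\medskip\noindent\textbf{(4) Backward extendability.}
On a general manifold, Theorem \ref{thm:an} shows that the time-one map has dense image in $X$, and the abstract Mittag-Leffler argument \cite[Chapter II, \S3.5]{Bo} produces ancient flows. The analogous density question for the Navier--Stokes equations goes back to Bardos and Tartar \cite{BT}; see \cite{CFKM,BLT}.

\subsection{Organization of the paper}
Section \ref{sec:an} reduces Theorem \ref{thm:an} to Propositions \ref{prop:delay} and \ref{prop:shock}, which are proved in Sections \ref{sec:hom} and \ref{sec:shock}. Section \ref{sec:multi} contains the uniform construction of multi-bubble flows. Theorem \ref{thm:geo} and Corollary \ref{cor} are proved in Section \ref{sec:geo}. Appendix \ref{app} collects potential estimates.

\subsection{Notation and conventions}
The letters $c,C$ denote positive constants, and $a\asymp b$ means $ca\le b\le Ca$. We set $\mcg:=(-L)^{-1}$; its kernel is comparable to $d(x,y)^{2-n}$. On $\R^n$, we set $\mcn:=(-\Delta)^{-1}$, $B_R:=B(0,R)$, and
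\[
U(y):=\Big(\frac{\sqrt{n(n-2)}}{1+|y|^2}\Big)^{\frac{n-2}2},\qquad \mfa:=\int_{\R^n}U^p,\qquad\mfm:=\int_{\R^n}U^{p+1},
\]
so that $-\Delta U=U^p$. The metric $g_U:=U^{4/(n-2)}g_{\R^n}$ is round on $\Ss^n=\R^n\cup\{\infty\}$. Its operator $L$ is $\varphi\mapsto U^{-p}\Delta(U\varphi)=\Delta_{g_U}\varphi-\varphi$. Direct integration and H\"older's inequality give, for $R\ge1$,
\be\label{pot}
\mcn\big(U^p\one_{\R^n\setminus B_R}\big)\le CR^{-2}U,\qquad
\mcn\big(|\varphi|\one_{B_R}\big)\le C_R\|\varphi\|_{L^n(B_R)}U .
\ee
The rescaled versions of \eqref{pot} also hold on $M$, by the bound on the kernel of $\mcg$.

\section{Proof of Theorem \ref{thm:an}}\label{sec:an}
\subsection{Setup}
A \emph{solution} of \eqref{forced} is a nonnegative function that is bounded on compact time intervals and satisfies the equation in distributions. If $F_1,F_2$ are solutions and $\rho:=F_1^p-F_2^p$, then $\partial_t\mcg\rho=F_2-F_1$. Hence
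\be\label{Hminus}
\frac d{dt}\int_M\rho\,\mcg\rho=-2\int_M\rho\,(F_1-F_2)\le-c\big(\|F_1(t)\|_\infty+\|F_2(t)\|_\infty\big)^{1-p}\int_M\rho\,\mcg\rho ,
\ee
and a solution is determined by its initial value. We use the standard facts that the Cauchy problem with bounded nonnegative data has a solution, continuous in time with values in $L^1$, and that the comparison principle holds. They follow by approximation with smooth positive data; see \cite{Va}.

We call a solution \emph{monotone} if it is nonincreasing in $t$. A monotone solution satisfies $LF\le0$. We need the following properties.
\begin{enumerate}
\item[(M1)] A monotone solution satisfies $\inf_MF(t)\ge c\int_MF(t)$, because the kernel of $\mcg$ is bounded below.
\item[(M2)] On a time interval where the source vanishes and $C^{-1}\le F\le C$, a monotone solution is smooth, with interior estimates depending only on $C$. Indeed, $F(t)$ is bounded in $H^1$, so the De Giorgi--Nash and Schauder estimates \cite{LSU} apply.
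\item[(M3)] A sequence of monotone solutions that is bounded in $L^1_{\rm loc}$ is bounded in $BV_{\rm loc}$, and so is precompact in $L^1_{\rm loc}$. The same holds for locally bounded sequences in coordinate charts in which the metrics converge smoothly.
\item[(M4)] A solution on $(M\setminus\{x_0\})\times\R$ that is bounded on compact time intervals is a solution on $M\times\R$. Cutting off a test function at distance $r$ from $x_0$ creates an error $O(r^{n-2})$.
\end{enumerate}

\begin{lemma}[The forced ancient solution]\label{lem:F}
Equation \eqref{forced} has exactly one solution $F[f,q]$ on $M\times\R$ with $\|F(t)\|_\infty=o(|t|^\kappa)$ as $t\to-\infty$, and it is monotone. If a smooth function $\Psi>0$ satisfies
\be\label{Psi}
f+\Psi^p\le-A\,L\Psi
\ee
for a constant $A>0$, then $F[f,q]\le\bar q(t)\Psi$, where $\bar q$ is a profile depending only on $A$ and on a profile that majorizes $q$.
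\end{lemma}
\begin{proof}
The function $\Psi=1$ satisfies \eqref{Psi} for some $A$. Fix any pair $(\Psi,A)$ satisfying \eqref{Psi}. For each $\epsilon>0$ with $p'\epsilon^{p-1}A\le1$, choose $T_\epsilon$ such that $Aq(t)\le\epsilon(T_\epsilon-t)_+^\kappa$ for all $t$. Then $\bar F:=\epsilon(T_\epsilon-t)_+^\kappa\Psi$ satisfies
\[
\partial_t\bar F^p-L\bar F\ge(T_\epsilon-t)_+^\kappa\Big[\frac\epsilon A(f+\Psi^p)-p'\epsilon^p\Psi^p\Big]\ge qf,
\qquad q(t)\,\mcg f\le\bar F(t).
\]
Solve \eqref{forced} from time $t_0$ with initial value $q(t_0)\mcg f$. This initial value is a stationary supersolution and $q$ is nonincreasing, so comparison with time translates shows that the solution is monotone. It lies below $\bar q\Psi$, where $\bar q:=\inf_\epsilon\epsilon(T_\epsilon-\cdot)_+^\kappa$. Letting $t_0\to-\infty$ and using (M3), we obtain $F[f,q]$.

For two solutions of size $o(|t|^\kappa)$, \eqref{Hminus} shows that $\int\rho\,\mcg\rho$ either vanishes identically or grows faster than every power of $|t|$ as $t\to-\infty$. The second alternative contradicts the growth assumption.
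\end{proof}

\begin{lemma}[Continuity]\label{lem:cont}
Suppose that $f_k\to f$ boundedly and almost everywhere, that $q_k\to q$ almost everywhere, and that the $q_k$ are majorized by one profile and vanish on $(t_1,\infty)$. Then $F[f_k,q_k](t)\to F[f,q](t)$ in $C^\infty(M)$ whenever $t_1<t<T[f,q]$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:F} with $\Psi=1$, (M3), and uniqueness give convergence in $L^1_{\rm loc}$. Monotonicity and (M1) give a uniform positive lower bound near time $t$, and (M2) applies.
\end{proof}

\subsection{The delay operator}
Let $\lambda>0$. Apply Lemma \ref{lem:F} on $(\Ss^n,g_U)$ with $f\equiv\lambda^\kappa$. By uniqueness, the solution is constant in space. Writing it as $\lambda^\kappa Q(t)$, we obtain a continuous profile $Q=:\mcr_\lambda q$ satisfying
\be\label{delay}
\lambda(Q^p)'=q-Q .
\ee
Since $Q$ is nonincreasing, $Q\ge q$ almost everywhere.

\begin{definition}[Reachable set]
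For a profile $q$ that vanishes on $(1,\infty)$, let $\mcd(q)$ be the closure in $C^\infty(M)$ of
\[
\big\{F[f,q](\cdot,t):\ 0\le f\in C^0(M),\ 1<t<T[f,q]\big\}.
\]
\end{definition}

\begin{prop}[Adding a generation]\label{prop:delay}
If $\mcr_\lambda q$ vanishes on $(1,\infty)$, then $\mcd(\mcr_\lambda q)\subset\mcd(q)$.
\end{prop}

\begin{prop}[Shock formation]\label{prop:shock}
Let $q\not\equiv0$ be a profile that vanishes on $(0,\infty)$. There exist $\lambda_k>0$ and integers $J_k$ such that the profiles $q_k:=\mcr_{\lambda_k}^{J_k}q$ vanish on $(1,\infty)$, are majorized by one profile, and converge pointwise to a profile $q_\infty$ with $q_\infty(1^-)>0$.
\end{prop}

\subsection{Completion of the proof of Theorem \ref{thm:an}}
The iterates $\mcr^j_{\lambda_k}q$ increase with $j$, so they vanish on $(1,\infty)$ for all $j\le J_k$. Proposition \ref{prop:delay} gives $\mcd(q_k)\subset\mcd(q)$, and Lemma \ref{lem:cont} then gives
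\be\label{Dinf}
\mcd(q_\infty)\subset\mcd(q).
\ee
Set $a:=q_\infty(1^-)$ and $f:=-a^{-1}Lu_*$. The solution $u:=F[f,a\one_{(-\infty,0)}]$ equals $u_*$ for $t\le0$. For $t>0$, it is the solution of \eqref{FD} with initial value $u_*$. By scaling and uniqueness,
\be\label{zoom}
\theta^{-\kappa}F[\theta^\kappa f,q_\infty](1+\theta t)=F[f,q_\infty(1+\theta\,\cdot)](t).
\ee
As $\theta\downarrow0$, the profiles $q_\infty(1+\theta\,\cdot)$ converge almost everywhere to $a\one_{(-\infty,0)}$. For $\theta\le1$, they are majorized by $q_\infty(1+\cdot)$. By Lemma \ref{lem:cont}, the function \eqref{zoom} converges to $u(t)$ in $C^\infty(M)$ for each small $t>0$. We choose $t$ small, then $\theta$ small, and apply \eqref{Dinf}. \qed

\section{The Homogenization Problem: Proof of Proposition \ref{prop:delay}}\label{sec:hom}
\subsection{Arrays of bubbles}\label{sub:array}
Fix $0\le f\in C^0(M)$ with $f\not\equiv0$. For large $k$, set $h:=1/k$, choose a maximal $2h$-separated set of points $x_i\in M$, and let $V_i$ be their Voronoi cells. Discard the points with $\int_{V_i}f=0$, and define $\ell_i>0$ by $\mfa\,\ell_i^{(n-2)/2}=\int_{V_i}f$. Then
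\be\label{array}
\ell_i^{\frac{n-2}2}\le Ch^n,\qquad \mfa\sum_i\ell_i^{\frac{n-2}2}\delta_{x_i}\rightharpoonup f\,dv_{g_0}\quad\text{as }k\to\infty .
\ee
In particular, $\max_i\ell_i/h\to0$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$, and equal to $0$ on $[1,\infty)$. Regarding $U$ as a function of the radius, we define
\[
W_i:=\ell_i^{-\frac{n-2}2}U\Big(\frac{d(\cdot,x_i)}{\ell_i}\Big),\qquad
\beta_k:=\sum_i\chi\Big(\frac{d(\cdot,x_i)}h\Big)W_i,\qquad \Psi_k:=1+\mcg\beta_k^p,
\]
and $\mathcal C_R:=\bigcup_iB(x_i,R\ell_i)$. The terms of $\beta_k$ have disjoint supports. The next lemma is proved in Appendix \ref{app1}.

\begin{lemma}[Estimates for the array]\label{lem:array}
With constants independent of $k$, $i$, and $R\ge1$, the following hold.
\begin{enumerate}
\item[(i)] $\sum_{j\ne i}W_j\le C$ in $B(x_i,h)$, $\ \Psi_k\asymp1+\sum_jW_j\asymp1+\beta_k$, and $\beta_k^p+\Psi_k^p\le-C\,L\Psi_k$.
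\item[(ii)] $\|\beta_k\|_{L^1}\to0$, $\ \beta_k^p\rightharpoonup f$ as measures, and $\int_{M\setminus\mathcal C_R}\beta_k^p\le CR^{-2}$.
\item[(iii)] $\|\mcg\beta_k^{p-1}\|_\infty\le C$ and $\int_{M\setminus B(x_i,R\ell_i)}\Psi_k^pW_i\le C(R^{-n}+h^n)$.
\end{enumerate}
\end{lemma}

\subsection{The homogenized equation}
We fix an orthonormal frame at each $x_i$ and write
\[
u^{(i)}(y,t):=\ell_i^{\frac{n-2}2}u\big(\exp_{x_i}(\ell_iy),t\big).
\]
The following statement will be used again in Section \ref{sec:geo}.

\begin{prop}[Homogenization]\label{prop:hom}
Let $q$ be a profile, possibly zero, and let $u_k$ be monotone solutions of $\partial_tu_k^p=Lu_k+q\beta_k^p$ on $M\times\R$. Assume the following.
\begin{enumerate}
\item[(H1)] For each $t$, we have $u_k(t)\le C(t)\Psi_k$, with $C(t)$ independent of $k$.
\item[(H2)] There is a function $v$ such that $u_k^{(i)}\to v$ in $L^1_{\rm loc}(\R^n\times\R)$ for every choice of indices $i=i(k)$.
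\item[(H3)] Both $q$ and $v$ vanish for $t>1$, and $Q:=q-\mfa^{-1}\frac d{dt}\int_{\R^n}v^p$ is a profile.
\item[(H4)] Every subsequential $L^1_{\rm loc}$ limit $F$ of $u_k$ satisfies $\|F(t)\|_\infty=o(|t|^\kappa)$ as $t\to-\infty$.
\end{enumerate}
Then $u_k(t)\to F[f,Q](t)$ in $C^\infty(M)$ whenever $1<t<T[f,Q]$.
\end{prop}
\begin{proof}
\textbf{Step 1: Weak convergence.}
On a compact time interval, we have $u_k\le K(1+\beta_k)$ for some $K$. By (M3) and Lemma \ref{lem:array}(ii), a subsequence converges in $L^1_{\rm loc}(M\times\R)$ to a function $F$, and $F\le K$ on this interval. Write
\[
u_k^p=\min\{u_k,2K\}^p+\big(u_k^p-(2K)^p\big)_+ .
\]
The first term tends to $F^p$ in $L^1$. The second is at most $C\beta_k^p$, so its integral outside $\mathcal C_R$ is at most $CR^{-2}$. On $\mathcal C_R$, whose volume tends to zero, it differs from $u_k^p$ by a bounded function. The convergence in (H2) is uniform in $i$, and the functions $u_k^{(i)}$ are uniformly bounded on $B_R$. Hence \eqref{array} gives $u_k^p\one_{\mathcal C_R}\rightharpoonup\mfa^{-1}f\int_{B_R}v^p$. Letting $R\to\infty$, we obtain
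\[
u_k^p\rightharpoonup F^p+\mfa^{-1}f\int_{\R^n}v^p .
\]
Passing to the limit in the equation yields $\partial_tF^p=LF+Qf$. By (H4) and Lemma \ref{lem:F}, $F=F[f,Q]$, and the whole sequence converges.

\medskip\noindent\textbf{Step 2: The remnants of the bubbles are small.}
Fix $1<t'<t''$. By (H2), (H3), and monotonicity, $u_k^{(i)}(t')\to0$ in $L^1(B_R)$, boundedly and uniformly in $i$. We apply the second estimate in \eqref{pot} on each ball of $\mathcal C_R$. Outside $\mathcal C_R$, we use $u_k^p\le C(1+\beta_k^p)$ and the first estimate. This gives
\[
\mcg u_k^p(t')\le C+\big(CR^{-2}+o(1)\big)\sum_iW_i ,
\]
where $C$ is independent of $R$. Since $\partial_t\mcg u_k^p=-u_k$ for $t>1$, monotonicity implies $(t''-t')u_k(t'')\le\mcg u_k^p(t')$. Therefore
\be\label{remnant}
u_k(t'')\le K+a_k\Psi_k\qquad\text{for some }K\ge1\text{ and }a_k\to0 .
\ee

\medskip\noindent\textbf{Step 3: The remnants disappear.}
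Let $\bar u:=K+a(t)\Psi_k$, where $a(t'')=a_k\le1$ and $a'=-c_1a^{1/p}$. Lemma \ref{lem:array}(i) gives $-L\bar u\ge c(1+a\Psi_k^p)$. Since $p-1+1/p\ge1$,
\[
-\partial_t\bar u^p\le Cc_1\big(a^{1/p}\Psi_k+a^{p-1+1/p}\Psi_k^p\big)\le Cc_1\big(1+a\Psi_k^p\big).
\]
Thus $\bar u$ is a supersolution of \eqref{FD} for a small $c_1$ independent of $k$. The function $a$ reaches zero after a time $Ca_k^{1-1/p}\to0$, and $u_k\le K$ from then on by \eqref{remnant}. Since $t''>1$ is arbitrary, the functions $u_k$ are uniformly bounded near each time $t>1$ for large $k$. Step 1, (M1), and (M2) complete the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:delay}}
Let $Q:=\mcr_\lambda q$ and $u_k:=F[\lambda^\kappa\beta_k^p,q]$. By Lemmas \ref{lem:F} and \ref{lem:array}(i), $u_k\le\bar q(t)\Psi_k$ for a profile $\bar q$ independent of $k$. This gives (H1) and (H4).

By (M3), every sequence $u_k^{(i)}$ has a subsequential limit $v$. It satisfies $v\le C\bar qU$ and $\partial_tv^p=\Delta v+\lambda^\kappa qU^p$. By (M4), $v/U$ solves \eqref{forced} on $(\Ss^n,g_U)$ with $f\equiv\lambda^\kappa$, so Lemma \ref{lem:F} forces $v=\lambda^\kappa QU$. This proves (H2). By \eqref{delay},
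\[
\lambda^\kappa q-\mfa^{-1}\frac d{dt}\int_{\R^n}v^p=\lambda^\kappa\big(q-\lambda(Q^p)'\big)=\lambda^\kappa Q ,
\]
so (H3) holds for the source profile $\lambda^\kappa q$. Proposition \ref{prop:hom} shows that $u_k(t)\to F[\lambda^\kappa f,Q](t)$ in $C^\infty(M)$ for $1<t<T[\lambda^\kappa f,Q]$. Since $f$ is arbitrary, $\mcd(Q)\subset\mcd(q)$. \qed

\section{Shock Formation: Proof of Proposition \ref{prop:shock}}\label{sec:shock}
For $\lambda>0$, set $m_j(t):=\int_t^\infty\mcr_\lambda^jq$. Each $m_j$ is convex, vanishes for large $t$, and is $o(|t|^{p'})$ as $t\to-\infty$. For $j\ge1$, it is of class $C^1$. Integration of \eqref{delay} gives
\be\label{HJ}
m_{j+1}-\lambda|m_{j+1}'|^p=m_j .
\ee

\medskip\noindent\textbf{Step 1: Two comparisons.}
Let $B\ge0$ and $\alpha_j,\alpha_{j+1}>0$, with $\alpha_{j+1}-p'\lambda\alpha_{j+1}^p\ge\alpha_j$. Then, on all of $\R$,
\be\label{upper}
m_j\le B+\frac{\alpha_j}{p'}(1-t)_+^{p'}\quad\Longrightarrow\quad m_{j+1}\le B+\frac{\alpha_{j+1}}{p'}(1-t)_+^{p'} .
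\ee
Indeed, $m_{j+1}$ minus the second barrier tends to $-\infty$ as $t\to-\infty$ and equals $-B$ for large $t$. At a positive maximum, the derivatives would agree, so that $|m_{j+1}'|^p=\alpha_{j+1}^p(1-t)_+^{p'}$. Then \eqref{HJ} would contradict the hypothesis.

Similarly, for $a>0$ and $t_1\in\R$,
\be\label{lower}
m_j\ge a(t_1-t)\quad\Longrightarrow\quad m_{j+1}\ge a(t_1+\lambda a^{p-1}-t).
\ee
Here the difference of the two sides of the conclusion is $C^1$ and bounded below. It therefore has a minimizing sequence along which its derivative tends to zero. By \eqref{HJ}, it is at least $\lambda(|m_{j+1}'|^p-a^p)$, which tends to zero along that sequence.

\medskip\noindent\textbf{Step 2: The critical depth.}
The supremum
\[
\alpha_*:=\sup_{t<1}p'm_0(t)(1-t)^{-p'}
\]
is positive and is attained at a point $t=1-d<0$. At this point, the convex function $m_0$ touches $\frac{\alpha_*}{p'}(1-t)^{p'}$ from below, so the tangent line of the latter supports $m_0$. With $a:=\alpha_*d^\kappa$, this gives
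\be\label{touch}
a\Big(1-\frac dp-t\Big)\le m_0(t)\le\frac{\alpha_*}{p'}(1-t)_+^{p'} .
\ee
Set $\Lambda_*:=\alpha_*^{1-p}/p$, so that $\Lambda_*a^{p-1}=d/p$.

Fix $\gamma\in(0,1)$ and an integer $J$, and let $\lambda:=\gamma^2\Lambda_*/J$. For $0<\alpha_0\le\alpha_*$, define $\alpha_j$ by
\[
\alpha_j^{1-p}:=\alpha_0^{1-p}-\frac{p\lambda j}\gamma\ \ge\ \alpha_0^{1-p}-\gamma\alpha_*^{1-p}\qquad\text{for }0\le j\le J .
\]
Then
\[
\alpha_{j+1}-\alpha_j\ge\frac{p'\lambda}\gamma\alpha_j^p,\qquad
\Big(\frac{\alpha_{j+1}}{\alpha_j}\Big)^{p-1}=1+\frac{p\lambda}\gamma\alpha_{j+1}^{p-1}\le1+\frac1{(1-\gamma)J}.
\]
We choose $J=J(\gamma)$ so large that $\alpha_j^p\ge\gamma\alpha_{j+1}^p$. Then \eqref{upper} applies for all $j<J$ and all $\alpha_0\le\alpha_*$.

\medskip\noindent\textbf{Step 3: Passage to the limit.}
Taking $\alpha_0=\alpha_*$ and $B=0$ shows that $m_J$ vanishes on $(1,\infty)$.

Next, let $\alpha_0=\epsilon\le\alpha_*/2$. Then $\alpha_J\le C\epsilon$, with $C=C(p)$. Since $m_0=o(|t|^{p'})$, the hypothesis of \eqref{upper} holds for $j=0$ with some $B=B_\epsilon$. Hence $m_J\le B_\epsilon+C\epsilon(1-t)_+^{p'}$, uniformly in $\gamma$. Because
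\[
(1+|t|)\,\mcr_\lambda^Jq(t)\le m_J(t-1-|t|),
\]
the supremum of the functions $\mcr_\lambda^Jq$ over all $\gamma$ is a profile.

Finally, \eqref{lower} and \eqref{touch} give $m_J\ge a\big(1-(1-\gamma^2)d/p-t\big)$. By Helly's theorem, $\mcr_\lambda^Jq$ converges pointwise to a profile $q_\infty$ along some sequence $\gamma\uparrow1$. Dominated convergence gives $\int_t^1q_\infty\ge a(1-t)$ for $t<1$. Thus $q_\infty(1^-)\ge a>0$. \qed

\section{Multi-bubble Flows with Uniform Estimates}\label{sec:multi}
Unless stated otherwise, the constants in this section depend only on $n$. In particular, they do not depend on the number of bubbles.

\subsection{Setup}
Let $(M,g_0)=(\Ss^n,g_U)$. For any constant $t_0$, the substitution
\be\label{change}
t=t_0-p'e^{-\tau/p'},\qquad U(x)u(x,t)=e^{-\tau/p}w(x,\tau)
\ee
transforms \eqref{FD} into
\be\label{res}
\partial_\tau w^p=\Delta w+w^p\quad\text{in }\R^n .
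\ee
A dot denotes $\partial_\tau$. We call $w$ \emph{compact} if $w/U$ is smooth and positive on $\Ss^n$.

We regard $P=(\mu,\xi)\in(0,\infty)\times\R^n$ as a point of the hyperbolic space $\Hh$ with metric $\mu^{-2}(d\mu^2+|d\xi|^2)$ and distance $d_\Hh$. Let $U_P(x):=\mu^{-(n-2)/2}U(y)$, where $y=(x-\xi)/\mu$. In the orthonormal frame $(\mu\partial_\mu,\mu\partial_\xi)$,
\be\label{omega}
\nabla_PU_P=\frac{n-2}2\,U_P\,\omega,\qquad \omega=(\omega^0,\omega'):=\Big(\frac{|y|^2-1}{|y|^2+1},\frac{2y}{|y|^2+1}\Big),
\ee
and $|\nabla_P^jU_P|\le C_jU_P$ for every $j$. Define
\[
\Phi_w(P):=\int_{\R^n}w^p\,U_P\,dx .
\]
Differentiating $\int U_P^{p+1}=\mfm$ twice shows that $\Phi_{U_{P_0}}$ has a critical point at $P_0$, with Hessian $-c_0\,\mathrm{Id}$ for some $c_0>0$. Suppose that
\be\label{near}
\int_{\R^n}|w^p-\alpha^pU_{P_0}^p|\,U_{P_0}\le\epsilon,\qquad\tfrac12\le\alpha\le\tfrac32,
\ee
with $\epsilon$ small. Then $\Phi_w$ is $C\epsilon$-close to $\alpha^p\Phi_{U_{P_0}}$ in $C^3$ near $P_0$. Hence $\Phi_w$ is uniformly concave on a ball of fixed radius about $P_0$ and has exactly one critical point $P$ there. We call $P$ the \emph{center of $w$ near $P_0$}. It satisfies
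\be\label{center}
d_\Hh(P,P_0)+|\Phi_w(P)-\alpha^p\mfm|+|\nabla^2\Phi_w(P)+\alpha^pc_0\,\mathrm{Id}|\le C\epsilon .
\ee

For $\bP=(P_1,\dots,P_N)\in\Hh^N$ with $N\ge2$, we write
\[
U_i:=U_{P_i},\qquad\sigma:=\sum_iU_i,\qquad\sigma_i:=\sigma-U_i,\qquad\vep_i=\vep_i(\bP):=\int_{\R^n}\sigma_iU_i^p .
\]

\begin{definition}[Closeness]
A compact solution $w$ of \eqref{res} is \emph{$\eta$-close} to a continuous curve $\bP(\tau)$ if $|w-\sigma|\le\eta\sigma$ and each $P_i(\tau)$ is a critical point of $\Phi_{w(\tau)}$. We then set $b_i(\tau):=\Phi_{w(\tau)}(P_i(\tau))-\mfm$.
\end{definition}

\begin{definition}[Dilute configurations]
A configuration $\bP^*=((\mu_i^*,\xi_i^*))_{i=1}^N$ is \emph{$\delta$-dilute} if there are disjoint balls $B_i^*=B(\xi_i^*,r_i)$ such that
\[
\mu_i^*\le\delta r_i\quad\text{and}\quad\|\mcn H^{p-1}\|_\infty\le\delta,\qquad\text{where }H:=\sum_iU_{P_i^*}\one_{\R^n\setminus B_i^*}.
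\]
We then set $\mck:=\{\bP:\mu_i\le2\mu_i^*,\ |\xi_i-\xi_i^*|\le r_i/4\text{ for all }i\}$ and $\bar\delta=\bar\delta(\bP):=\delta\max_i\mu_i/\mu_i^*$.
\end{definition}

The next lemma is proved in Appendix \ref{app2}.

\begin{lemma}[Interaction estimates]\label{lem:int}
Let $\delta$ be small and $\bP\in\mck$.
\begin{enumerate}
\item[(i)] $\vep_i\le C\bar\delta^{1/2}$, $\ \vep_i\asymp\sum_{j\ne i}\int_{B(\xi_j,\mu_j)}U_j^pU_i$, and $\sigma_i\asymp\vep_i\mu_i^{-(n-2)/2}$ in $B(\xi_i,r_i/4)$.
\item[(ii)] $\int\sigma_i^pU_i\le C\vep_i$.
\item[(iii)] For $R\ge1$ and $\Omega_R:=\R^n\setminus\bigcup_iB(\xi_i,R\mu_i)$, we have $\mcn(\sigma^p\one_{\Omega_R})\le C(R^{-2}+\bar\delta)\sigma$.
\end{enumerate}
\end{lemma}

If $w$ is $\eta$-close to a curve in $\mck$, then (ii) gives \eqref{near} with $P_0=P_i$, $\alpha=1$, and $\epsilon=C(\eta+\vep_i)$. So the critical points $P_i(\tau)$ are nondegenerate, and the curve is smooth. Likewise, if $\bP^0\in\mck$ and $\alpha_i\in[\frac12,\frac32]$, then $\sum_j\alpha_jU_{P_j^0}$ satisfies \eqref{near} with $P_0=P_i^0$, $\alpha=\alpha_i$, and $\epsilon=C\vep_i(\bP^0)$.

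\begin{prop}[Uniform existence]\label{prop:exist}
For every sufficiently small $\eta>0$, there is $\delta=\delta(n,\eta)>0$ with the following property. Let $N\ge2$, let $\bP^*$ be $\delta$-dilute, and let $|b_i^*|\le\vep_i(\bP^*)^{2/3}$. Then \eqref{res} has a compact solution on $(-\infty,0]$ that is $\eta$-close to a curve $\bP(\tau)\in\mck$ with
\be\label{terminal}
\bP(0)=\bP^*,\qquad b_i(0)=b_i^*,
\ee
and
\be\label{ode}
c\,\vep_i\le\frac{\dot\mu_i}{\mu_i}\le|\dot P_i|\le C\vep_i,\qquad|b_i|\le e^{\tau/p'}|b_i^*|+C\vep_i .
\ee
As $\tau\to-\infty$, the scales $\mu_i$ tend to zero, the points $\xi_i$ converge to distinct limits, and $\sup|w/\sigma-1|\to0$.
\end{prop}

\begin{prop}[Identification of two-bubble flows]\label{prop:uniq}
Let $\eta$ be sufficiently small. Let $w$ and $\tilde w$ be compact solutions of \eqref{res} on $(-\infty,0]$ that are $\eta$-close to curves $(P_1,P_2)$ and $(\tilde P_1,\tilde P_2)$, respectively. Assume that $\int U_{P_1}^pU_{P_2}\le\eta$ and $|\dot P_i|\le\eta$ for all $\tau$. If $\tilde P_i(0)=P_i(0)$ and $\tilde b_i(0)=b_i(0)$ for $i=1,2$, then $\tilde w=w$ and $\tilde P_i=P_i$.
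\end{prop}

\subsection{A priori estimates}
We always take $\delta$ so small that $\vep_i\le\eta^3$ on $\mck$.

\begin{lemma}\label{lem:apriori}
In the setting of Proposition \ref{prop:exist}, let $w$ be a compact solution on $[-T,0]$, $T\ge0$, with
\be\label{initial}
w(-T)=\sum_i\alpha_iU_{P_i^0},\qquad\alpha_i\in[\tfrac12,\tfrac32],\quad\bP^0\in\mck .
\ee
Suppose that $w$ is $\eta$-close to a curve in $\mck$ satisfying \eqref{terminal}, and that $P_i(-T)$ is the center of $w(-T)$ near $P_i^0$. Then \eqref{ode} holds, and
\be\label{improve}
|\alpha_i-1|+d_\Hh(P_i^0,P_i(-T))\le C\vep_i(-T)^{2/3},\qquad
\sup_{\R^n}\Big|\frac w\sigma-1\Big|(\tau)\le\varpi\big(\bar\delta(\bP(\tau))\big).
\ee
Here $\varpi$ depends only on $n$ and $\eta$, and $\varpi(r)\to0$ as $r\to0$.
\end{lemma}
\begin{proof}
In Steps 1--4, we fix $i$ and omit it from $P_i$, $b_i$, and $\vep_i$. We work with the round metric $U_i^{4/(n-2)}g_{\R^n}$, whose volume form is $d\nu=U_i^{p+1}dx$. Norms, gradients, and integrals in these steps refer to this metric. Set
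\[
z:=\frac w{U_i}=1+\phi,\qquad\varsigma:=\frac{\sigma_i}{U_i},\qquad\psi:=\min\{\phi,2\eta\},\qquad D:=z^p-1-p\phi\ge0,\qquad I:=\int D\,d\nu .
\]
Closeness gives $-\eta\le\phi\le\eta+2\varsigma$, so $\phi\le4\varsigma$ wherever $\phi\ne\psi$. By Lemma \ref{lem:int}(ii), $\int(\varsigma+\varsigma^p)\,d\nu\le C\vep$. Consequently,
\be\label{Ibound}
\int(\phi-\psi)\,d\nu\le C\vep,\qquad I\le C\|\psi\|_2^2+C\vep\le C\eta^2 .
\ee

\medskip\noindent\textbf{Step 1: Modulation equations.}
The first nonzero eigenvalue of the Laplacian of the round metric is $p-1$, and the components of $\omega$ span its eigenspace. By definition,
\be\label{orth}
\int(z^p-1)\,\omega\,d\nu=0,\qquad b=\int(z^p-1)\,d\nu=p\int\phi\,d\nu+I .
\ee
We differentiate $\nabla\Phi_w(P)=0$ and $b=\Phi_w(P)-\mfm$ in time. Using \eqref{res}, $-\Delta U_P=U_P^p$, and $-\Delta\nabla_PU_P=pU_P^{p-1}\nabla_PU_P$, we find
\be\label{mod}
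-\nabla^2\Phi_w(P)\,\dot P=\frac{n-2}2\int D\,\omega\,d\nu,\qquad
\dot b=\int(z^p-z)\,d\nu=\frac b{p'}+\frac Ip .
\ee
By \eqref{center}, $-\nabla^2\Phi_w(P)=c_0\,\mathrm{Id}+O(\eta)$. Thus $|\dot P|\le CI\le C\eta^2$. Since this holds for every bubble, \eqref{omega} gives
\be\label{slow}
|\dot\vep|\le C\eta^2\vep .
\ee

\medskip\noindent\textbf{Step 2: The truncated energy.}
Define
\[
\Upsilon(z):=\int_1^zp\zeta^{p-1}\min\{\zeta-1,2\eta\}\,d\zeta,\qquad E:=\int\Upsilon(z)\,d\nu .
\]
Then $c\psi^2\le\Upsilon(z)\le C\psi^2+C\eta(\varsigma+\varsigma^p)$, so
\be\label{Ecomp}
c\|\psi\|_2^2\le E\le C\|\psi\|_2^2+C\eta\vep .
\ee
Differentiating $E=\int_{\R^n}\Upsilon(w/U_P)U_P^{p+1}dx$ gives
\[
\dot E=\int\big(-|\nabla\psi|^2+(p-1)\psi\phi+\psi D\big)\,d\nu
+\frac{n-2}2\,\dot P\cdot\int\big((p+1)\Upsilon-z\Upsilon'\big)\,\omega\,d\nu .
\]
We have $|\psi|\le2\eta$ and $|(p+1)\Upsilon-z\Upsilon'|\le C\eta(1+z^p)$. Together with \eqref{Ibound} and $|\dot P|\le CI$, this yields
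\[
\dot E\le-\int\big(|\nabla\psi|^2-(p-1)\psi^2\big)\,d\nu+C\eta(\vep+I).
\]
Since $p\psi=(z^p-1)-D-p(\phi-\psi)$, \eqref{Ibound} and \eqref{orth} bound the projections of $\psi$ onto $1$ and $\omega$ by $C(|b|+I+\vep)$. On the orthogonal complement of these functions, the quadratic form above is coercive. Using \eqref{Ibound} and \eqref{Ecomp}, we conclude for small $\eta$ that
\be\label{Edot}
\dot E\le-cE+C\eta\vep+Cb^2 .
\ee
At time $-T$, \eqref{center} gives
\be\label{init2}
d_\Hh(P_i^0,P_i(-T))\le C\vep,\qquad|\alpha_i-1|\le C(|b|+\vep).
\ee
Here we used $\vep_i(\bP^0)\asymp\vep_i(-T)$, which holds because $d_\Hh(P_j^0,P_j(-T))\le1$ for all $j$. It follows that $|\psi|\le C(|b|+\vep)+\min\{2\eta,C\varsigma\}$ at that time. Hence
\be\label{Einit}
E(-T)\le C\eta\vep(-T)+Cb(-T)^2 .
\ee

\medskip\noindent\textbf{Step 3: Closing the integral estimates.}
Let $\Theta:=\max_{[-T,0]}E/\vep$. By \eqref{Ibound} and \eqref{Ecomp}, $I\le C\min\{(1+\Theta)\vep,\eta^2\}$. The second equation in \eqref{mod} gives
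\[
b(\tau)=e^{\tau/p'}b^*-\frac1p\int_\tau^0e^{(\tau-\tau')/p'}I(\tau')\,d\tau' .
\]
By \eqref{slow}, the first term is at most $\vep(\tau)^{2/3}$ in absolute value, and the second is at most $C\min\{(1+\Theta)\vep(\tau),\eta^2\}$. Since $\vep\le\eta^3$, we obtain $b^2\le C\eta(1+\Theta)\vep$. Inserting this in \eqref{Edot} and \eqref{Einit}, and using \eqref{slow}, we find $\Theta\le C\eta(1+\Theta)$. Thus, for small $\eta$,
\be\label{closed}
\|\psi\|_2^2\le C\eta\vep,\qquad I\le C\vep,\qquad|b|\le e^{\tau/p'}|b^*|+C\vep\le C\vep^{2/3}.
\ee
Together with \eqref{init2}, this proves the first estimate in \eqref{improve}.

\medskip\noindent\textbf{Step 4: Monotonicity of the scales.}
Let $j\ne i$. On $B(\xi_j,\mu_j)$, Lemma \ref{lem:int}(i) gives $U_i\le\sigma_j\le C\vep_jU_j$. Hence $z$ is large there, and $D\,d\nu\ge cU_j^pU_i\,dx$. Summing over $j$ gives $I\ge c\vep$.

On $\{|y|\le2\}$, we have $\varsigma\le C\vep$ and thus $\phi=\psi$. By \eqref{closed}, the integral of $D$ over this set is at most $C\eta\vep\le C\eta I$. Outside this set, $\omega^0\ge3/5$. Therefore $\int D\omega^0\,d\nu\ge I/2$, and \eqref{mod} gives $\dot\mu_i/\mu_i\ge cI\ge c\vep$. This completes the proof of \eqref{ode}.

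\medskip\noindent\textbf{Step 5: Pointwise estimates.}
In this step, $o(1)$ denotes a quantity that tends to zero with $\bar\delta(\bP(\tau))$, uniformly in $N$, $T$, and $i$. By Step 4, $\bar\delta$ is no larger at earlier times. The initial value is superharmonic, and the flow preserves nonnegative scalar curvature. Thus $\Delta w\le0$, and $e^{-\tau/p}w$ is nonincreasing in $\tau$.

Fix $R$. On $B(\xi_i,R\mu_i)$, we have $\varsigma=o(1)$ and so $\phi=\psi$. By \eqref{closed}, $\phi=o(1)$ in $L^n(B_R)$ in the variable $y$. We apply both estimates in \eqref{pot} to each bubble and Lemma \ref{lem:int}(iii) to $\Omega_R$. For $V:=\mcn w^p$, this gives $|V-\sigma|\le(CR^{-2}+o(1))\sigma$. Since $R$ is arbitrary, $V=(1+o(1))\sigma$.

By \eqref{res}, $\partial_\tau(e^{-\tau}V)=-e^{-\tau}w$. Fix $\vartheta\in(0,1)$. If $\tau\ge-T+\vartheta$, monotonicity gives
\[
\vartheta\,w(\tau)\le\int_0^\vartheta e^rw(\tau-r)\,dr=e^\vartheta V(\tau-\vartheta)-V(\tau)=\big(e^\vartheta-1+o(1)\big)\sigma(\tau),
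\]
where we used $|\dot P_i|=o(1)$. If $\tau\le-T+\vartheta$, then $w(\tau)\le e^{\vartheta/p}w(-T)\le(e^{\vartheta/p}+o(1))\sigma(\tau)$ by the first estimate in \eqref{improve}. Since $\vartheta$ is arbitrary, $w\le(1+o(1))\sigma$.

For the lower bound, let $G_R$ be the convolution of the Newtonian kernel with a radial mollifier of width $1/R$. It does not exceed the Newtonian kernel. With the cutoff $\chi$ from Subsection \ref{sub:array}, define
\[
\mathcal J\varphi(y):=\int_{\R^n}G_R(y-y')\,\chi(|y'|/R)\,(-\Delta\varphi)(y')\,dy' .
\]
Integration by parts gives $|\mathcal J\varphi|\le C_R\|\varphi\|_{L^1(B_R)}U$. Also, \eqref{pot} and $|\nabla U|\le CU$ give $\mathcal JU\ge(1-C/R)U$. Now $w=\mcn(-\Delta w)$ with $-\Delta w\ge0$, and the balls $B(\xi_i,R\mu_i)$ are disjoint. Applying $\mathcal J$ to $w$ in the rescaled variable of each bubble and summing, we obtain $w\ge(1-C/R-o(1))\sigma$. This proves \eqref{improve}.
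\end{proof}

\subsection{Proof of Proposition \ref{prop:exist}}
We take $\delta$ so small that $\varpi\le\eta/2$ on $(0,2\delta]$. Let $\mathcal Z:=(\frac12,\frac32)^N\times\operatorname{int}\mck$, with points $\zeta=(\boldsymbol\alpha,\bP^0)$. Let $\mathcal W$ be the set of $(T,\zeta)\in[0,\infty)\times\mathcal Z$ with the following property: the solution with initial value \eqref{initial} is compact on $[-T,0]$ and, for some $\eta'<\eta$, is $\eta'$-close to a curve in $\operatorname{int}\mck$ that starts at the centers near $\bP^0$. Since the critical points are nondegenerate, this curve is unique, $\mathcal W$ is relatively open, and
\[
\Gamma:\mathcal W\to\R^N\times\Hh^N,\qquad\Gamma(T,\zeta):=(\mathbf b(0),\bP(0)),
\]
is continuous.

We claim that $\Gamma^{-1}(\mathbf b^*,\bP^*)\cap\{T\le T_0\}$ is compact for each $T_0$. Lemma \ref{lem:apriori} applies on this set. By \eqref{ode}, $|\dot\xi_i|\le C\dot\mu_i$, so
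\[
e^{-T_0}\mu_i^*\le\mu_i\le\mu_i^*,\qquad|\xi_i-\xi_i^*|\le C\mu_i^*\le r_i/8 .
\]
By \eqref{improve}, $\zeta$ stays in a compact subset of $\mathcal Z$. The functions $w/U$ have uniform positive upper and lower bounds, and the curves are uniformly Lipschitz. Every limit is therefore a compact solution that is $\eta/2$-close to a curve in $\operatorname{int}\mck$. This proves the claim.

By homotopy invariance, the Brouwer degree of $\Gamma(T,\cdot)$ at $(\mathbf b^*,\bP^*)$, on the slice of $\mathcal W$ at $T$, is independent of $T$. At $T=0$, this slice contains the product of balls
\[
\{|\alpha_i-1|\le c\eta,\ d_\Hh(P_i^0,P_i^*)\le c\eta\text{ for all }i\},
\]
and by \eqref{improve} all preimages lie in its interior if $\delta$ is small. On this product, \eqref{center} shows that the $i$-th component of $\Gamma(0,\zeta)$ is within $C\delta^{1/2}$ of $(\mfm(\alpha_i^p-1),P_i^0)$. Also $|b_i^*|\le C\delta^{1/3}$. Hence the degree is one.

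Thus \eqref{terminal} can be achieved for every $T$. Letting $T\to\infty$ and using parabolic regularity, we obtain a compact ancient solution that satisfies \eqref{terminal}, \eqref{ode}, and the second estimate in \eqref{improve}.

It remains to show that all scales tend to zero; the other limits then follow from $|\dot\xi_i|\le C\dot\mu_i$ and \eqref{improve}. Suppose that $\mu_1$ has a positive limit as $\tau\to-\infty$. Then $\vep_1$ is integrable by \eqref{ode}. With constants that may depend on the solution, \eqref{epsij} gives $\vep_j\le C\mu_j^{(n-2)/2}\le C\vep_1$ for $j\ne1$. So every $\vep_j$ is integrable, and every $\mu_j$ has a positive limit. Then $\vep_1$ is bounded below, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:uniq}}
Here $o(1)$ refers to $\eta\to0$. Let $(\tau_1,0]$ be the maximal interval on which $d_\Hh(P_i,\tilde P_i)<\sqrt\eta$ for $i=1,2$. On this interval, set
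\[
\rho:=\tilde w^p-w^p=a\,(\tilde w-w),\qquad\|\rho\|^2:=\int\rho\,\mcn\rho,\qquad\mathcal A:=\int\frac{\rho^2}a ,
\]
where $a=p(1+O(\sqrt\eta))\sigma^{p-1}$. Since $|\rho|\le C\sqrt\eta\,\sigma^p$, Sobolev's inequality gives
\be\label{rhosmall}
\|\rho\|\le C\sqrt\eta .
\ee
Let $Z$ run over the functions $U_i$ and the components of $\nabla_PU_P|_{P=P_i}$, for $i=1,2$. Let $\Pi$ be the vector with entries $\Pi_Z:=\int\rho Z$. By hypothesis, $\Pi(0)=0$.

We have $\partial_\tau\rho=\Delta(\rho/a)+\rho$ and $-\Delta Z=\lambda_ZU_i^{p-1}Z$, with $\lambda_Z\in\{1,p\}$. Hence
\be\label{cone1}
\frac12\frac d{d\tau}\|\rho\|^2=\|\rho\|^2-\mathcal A,\qquad
\dot\Pi_Z=\Big(1-\frac{\lambda_Z}p\Big)\Pi_Z+o(1)\mathcal A^{1/2}.
\ee
For the error term, we used the Cauchy--Schwarz inequality, $|\dot Z|\le C\eta U_i$, and
\[
\int a\Big(\frac{pU_i^{p-1}}a-1\Big)^2U_i^2=o(1).
\]
To verify the last estimate, let $j\ne i$ and $\vartheta\in(0,1)$. The set $\{U_j\le\vartheta U_i\}$ contributes at most $C(\vartheta^2+\eta)$, and its complement at most $C_\vartheta\int U_j^pU_i\le C_\vartheta\eta$.

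We recall the spectral inequality for weakly interacting bubbles \cite{Ba}, \cite[Section 3]{FG}: there is $c>0$ such that, if $\int U_1^pU_2$ is small, then
\[
p\int\sigma^{p-1}\varphi^2\le(1-c)\int|\nabla\varphi|^2
\]
for all $\varphi\in\dot H^1(\R^n)$ that are $\dot H^1$-orthogonal to the functions $Z$. We decompose $\mcn\rho$ orthogonally, noting that $\int\nabla\mcn\rho\cdot\nabla Z=\Pi_Z$. After decreasing $c$, this gives $\int a(\mcn\rho)^2\le(1-c)\|\rho\|^2+C|\Pi|^2$. Since $2\|\rho\|^2\le\mathcal A+\int a(\mcn\rho)^2$, we obtain
\be\label{cone2}
\mathcal A\ge(1+c)\|\rho\|^2-C|\Pi|^2 .
\ee

Let $\mathcal Q:=\|\rho\|^2-K|\Pi|^2$, with $K=K(n)$ large. For small $\eta$, \eqref{cone1} and \eqref{cone2} imply $\dot{\mathcal Q}\le-c\mathcal A\le-c\mathcal Q$ whenever $\mathcal Q\ge0$. Suppose that $\rho(0)\ne0$. Then $\mathcal Q(\tau)\ge e^{c|\tau|}\mathcal Q(0)>0$ on $(\tau_1,0]$, so $\tau_1$ is finite by \eqref{rhosmall}. At time $\tau_1$, we have $d_\Hh(P_i,\tilde P_i)=\sqrt\eta$ for some $i$. Since $\nabla\Phi_w(P_i)=0$ and $\Phi_{\tilde w}$ is uniformly concave near its critical point $\tilde P_i$,
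\[
|\Pi|\ge|\nabla\Phi_{\tilde w}(P_i)|\ge c\sqrt\eta .
\]
With \eqref{rhosmall}, this contradicts $\mathcal Q(\tau_1)\ge0$ if $K$ was chosen large enough.

Thus $\tilde w(0)=w(0)$. The function $(\tilde w-w)/U$ solves a linear parabolic equation with smooth coefficients on $\Ss^n$, so backward uniqueness \cite{BT} gives $\tilde w=w$. The curves agree because centers are locally unique. \qed

\section{Proof of Theorem \ref{thm:geo}}\label{sec:geo}
The necessity of $R_{g_*}\ge0$ follows from \eqref{Rpos}. If $R_{g_*}\equiv0$, then $g_*$ is a static ancient flow. Otherwise, the conformal Laplacian of $g_*$ is positive, and the conformal class contains a metric $g_0$ with $R_{g_0}>0$. Writing $g_*=u_*^{4/(n-2)}g_0$, we have $u_*+\epsilon\in X$ for all $\epsilon>0$. It therefore suffices to find an ancient solution of \eqref{FD}, of the required type, whose value at time zero lies in a given nonempty open set $\mathcal U_0\subset X$.

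\subsection{Closed manifolds: proof of \textup{(i)}}
Let $\mathcal S$ be the time-one map of \eqref{FD}. It is a continuous map from an open subset of $X$ into $X$. Apply Theorem \ref{thm:an} with $q=\one_{(-\infty,0)}$. For large $k$, the function $\theta_k^{-\kappa}F[f_k,q](\cdot,t_k+\theta_kt)$ is a smooth monotone solution of \eqref{FD} for $-2\le t\le0$. By the strong maximum principle for the scalar curvature, it belongs to $X$ for $t\ge-1$. Hence $\mathcal S$ has dense image in $X$.

The set $X$ is open in a Fr\'echet space, so it carries a complete metric. By density and continuity, we can choose nonempty open sets $\mathcal U_j\subset X$, $j\ge1$, such that
\[
\overline{\mathcal U_j}\subset\mathcal S^{-1}(\mathcal U_{j-1}),\qquad\operatorname{diam}\mathcal S^i(\mathcal U_j)\le2^{-j}\quad\text{for }0\le i\le j .
\]
Pick $\varphi_j\in\mathcal U_j$. For each $i\ge1$, the sequence $(\mathcal S^{j-i}\varphi_j)_{j\ge i}$ is Cauchy and has a limit $u_i\in\overline{\mathcal U_i}$. By continuity, $\mathcal Su_{i+1}=u_i$, and $\mathcal Su_1\in\mathcal U_0$. The flows starting from $u_i$ at time $-i$ fit together into the required ancient solution. \qed

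\subsection{Approximation by multi-bubble flows: proof of \textup{(ii)}}
We take $g_0=g_U$. Fix $\eta$ and $\delta$ so that Propositions \ref{prop:exist} and \ref{prop:uniq} apply and the solutions of Proposition \ref{prop:exist} satisfy $\vep_i+|\dot P_i|\le\eta$.

\medskip\noindent\textbf{Step 1: The building block.}
For small $\mu^*$, the two points $(\mu^*,\pm\mathbf e_1)$ form a $\delta$-dilute configuration with radii $1$. Proposition \ref{prop:exist} with $\mathbf b^*=0$ gives a solution $w^\circ$ with curves $P_l^\circ=(\mu_l^\circ,\xi_l^\circ)$, $l=1,2$. For small $\mu^*$, \eqref{ode} gives
\be\label{bcirc}
|b_l^\circ|\le(\vep_l^\circ)^{2/3}\quad\text{for all }\tau\le0 .
\ee
Moreover, $\bar\mu(\tau):=\max_l\mu_l^\circ(\tau)\to0$ as $\tau\to-\infty$.

Let $v/U$ be the monotone solution of \eqref{FD} that corresponds to $w^\circ$ under \eqref{change}, continued to all later times. It becomes extinct in finite time. We fix $t_0$ in \eqref{change} so that the extinction time is $0$. By the divergence theorem,
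\[
Q(t):=-\mfa^{-1}\frac d{dt}\int_{\R^n}v^p=-\mfa^{-1}\int_{\R^n}\Delta v=\lim_{|y|\to\infty}\frac{v(y,t)}{U(y)} .
\]
Thus $Q$ is nonincreasing, positive for $t<0$, and zero for $t>0$. For $\tau\le0$, it is at most $Ce^{-\tau/p}\bar\mu(\tau)^{(n-2)/2}$. Since $e^{-\tau/p}=((t_0-t)/p')^\kappa$, the function $Q$ is a profile. This is where two bubbles are needed: for a single shrinking sphere, $Q$ would be a multiple of $|t|^\kappa$.

By Theorem \ref{thm:an}, there are $f$, $\theta>0$, and $t_*\in(1,T[f,Q])$ such that
\be\label{target}
\theta^{-\kappa}F[f,Q](t_*)\in\mathcal U_0 .
\ee
By Lemma \ref{lem:cont}, we may assume that $f$ vanishes near the point $\infty\in\Ss^n$.

\medskip\noindent\textbf{Step 2: An array of building blocks.}
Take the points $x_i$ and scales $\ell_i$ associated with $f$ in Subsection \ref{sub:array}. For large $k$, the support of $\beta_k$ lies in a fixed compact subset of $\R^n$. Set
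\[
\bar\ell_i:=\ell_iU(x_i)^{-\frac2{n-2}},\qquad A_i(y):=x_i+\bar\ell_iy,\qquad A_i(\mu,\xi):=(\bar\ell_i\mu,A_i(\xi)).
\]
The last map is an isometry of $\Hh$, and $U_{A_i(1,0)}\asymp UW_i$. We use the normalized coordinate frame at $x_i$. Then $u^{(i)}$ and $\bar\ell_i^{(n-2)/2}(Uu)\circ A_i$ differ by a factor and a change of variables that tend smoothly to $1$ and to the identity on compact sets, uniformly in $i$.

For $\tau_0<0$, consider the configuration and data
\[
P_{il}^*:=A_i(P_l^\circ(\tau_0)),\qquad r_{il}:=\bar\ell_i/2,\qquad b_{il}^*:=b_l^\circ(\tau_0).
\]
The corresponding balls are disjoint for large $k$. By Lemma \ref{lem:array}(i), $H\le C\bar\mu(\tau_0)^{(n-2)/2}U(1+\beta_k)$. Since $U\asymp1$ on the support of $\beta_k$, Lemma \ref{lem:array}(iii) gives
\[
\|\mcn H^{p-1}\|_\infty\le C\bar\mu(\tau_0)^2\big(\|\mcn U^{p-1}\|_\infty+\|\mcg\beta_k^{p-1}\|_\infty\big)\le C\bar\mu(\tau_0)^2,
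\]
with $C$ independent of $k$ and $\tau_0$. We can therefore fix $\tau_0$, \emph{independently of $k$}, so that the configuration is $\delta$-dilute. Adding bubbles only increases the interactions, so \eqref{bcirc} gives $|b_{il}^*|\le\vep_{il}(\bP^*)^{2/3}$.

Proposition \ref{prop:exist}, translated in time, gives solutions $w_k$ on $(-\infty,\tau_0]$ with curves $P_{il}=(\mu_{il},\xi_{il})$ and these terminal data. Let $u_k$ be the corresponding monotone solutions of \eqref{FD}, with the same $t_0$ in \eqref{change}, continued to all later times.

\medskip\noindent\textbf{Step 3: Verification of the hypotheses of Proposition \ref{prop:hom}.}
We take $q=0$ there. Hypothesis (H3) was checked in Step 1. Since $|\dot P_{il}|\le1$, we have
\be\label{wk}
w_k(\tau)\le C(\tau)\,U\sum_iW_i\le C(\tau)\,U\Psi_k\qquad\text{for }\tau\le\tau_0 .
\ee
Together with monotonicity, this proves (H1).

For (H2), choose indices $i=i(k)$. Along a subsequence, $u_k^{(i)}$ converges in $L^1_{\rm loc}$ to a function $\tilde v$, and the curves $A_i^{-1}(P_{il})$ converge locally uniformly to curves $\tilde P_l$. By (M4), $\tilde v/U$ is a monotone solution on $\Ss^n\times\R$. Let $\tilde w$ correspond to $\tilde v/U$ under \eqref{change}, and set $\tilde w_k:=\bar\ell_i^{(n-2)/2}w_k\circ A_i$.

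By Lemma \ref{lem:array}(i), the bubbles from the other blocks tend to zero on compact sets after this rescaling. Hence, for $\tau\le\tau_0$, the functions $\tilde w_k$ are locally bounded above and below. They converge to $\tilde w$ locally uniformly, and
\[
|\tilde w-\tilde\sigma|\le\eta\tilde\sigma,\qquad\tilde\sigma:=U_{\tilde P_1}+U_{\tilde P_2}.
\]
By (M2), $\tilde w$ is compact. Estimate \eqref{wk} and Lemma \ref{lem:array}(iii) give
\[
\int_{|y|>R}\tilde w_k^p\,U\,dy\le C(\tau)(R^{-n}+h^n).
\]
Therefore $\Phi_{\tilde w_k(\tau)}\to\Phi_{\tilde w(\tau)}$ in $C^1_{\rm loc}(\Hh)$. It follows that $\tilde w$ is $\eta$-close to $(\tilde P_1,\tilde P_2)$ and has the same data at $\tau_0$ as $w^\circ$. Proposition \ref{prop:uniq} gives $\tilde w=w^\circ$ and $\tilde P_l=P_l^\circ$ for $\tau\le\tau_0$. By \eqref{Hminus}, $\tilde v=v$ for all times. This proves (H2).

The same argument shows that, for fixed $\tau\le\tau_0$ and large $k$, we have $\mu_{il}(\tau)\le2\bar\mu(\tau)\bar\ell_i$ for all $i,l$. Outside $\bigcup_iA_i(B_3)$, a set whose volume tends to zero, we thus have $w_k(\tau)\le C\bar\mu(\tau)^{(n-2)/2}U(1+\beta_k)$, with $C$ independent of $\tau$. Every limit $F$ of $u_k$ therefore satisfies
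\[
F\le Ce^{-\tau/p}\bar\mu(\tau)^{\frac{n-2}2}=o(|t|^\kappa),
\]
which is (H4).

\medskip\noindent\textbf{Step 4: Conclusion.}
By Proposition \ref{prop:hom} and \eqref{target}, $\theta^{-\kappa}u_k(\cdot,t_*+\theta t)$ is, for large $k$, a smooth ancient solution whose value at $t=0$ lies in $\mathcal U_0$. Its number of bubbles $N_k$ is twice the number of points $x_i$, so $N_k\to\infty$.

Fix such a $k$, and let $g(s)$ be the corresponding Yamabe flow. By the last assertion of Proposition \ref{prop:exist}, the measures $w_k^{p+1}dx$ converge on $\Ss^n$, as $\tau\to-\infty$, to a sum of $N_k$ distinct point masses, each of size $\mfm$. This is the second limit in \eqref{multi}. It also shows that the ratio of $\Vol_{g(s)}(\Ss^n)$ to the volume of a shrinking round sphere tends to $N_k$. Since $\frac d{ds}\Vol_{g(s)}(\Ss^n)^{2/n}=-\mcy(g(s))$ and $\mcy(g(s))$ is monotone, the first limit in \eqref{multi} follows. \qed

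\subsection{Proof of Corollary \ref{cor}}
For (i), apply Theorem \ref{thm:geo}(i) to $g(s_0)$, translate time, and use continuous dependence on the initial value. For (ii), let $g$ be ancient. The same argument with Theorem \ref{thm:geo}(ii), applied for every $s_0<0$, shows that $g$ is a limit of multi-bubble flows whose numbers of bubbles tend to infinity. By \eqref{multi}, each of the closed sets $\{g:\sup_s\mcy(g(s))\le j\}$, $j\ge1$, therefore has empty interior. \qed

\appendix
\section{Technical Arguments}\label{app}
\subsection{Proof of Lemma \ref{lem:array}}\label{app1}
Write $\chi_i:=\chi(d(\cdot,x_i)/h)$. By \eqref{array} and the separation of the points,
\be\label{riemann}
W_i(x)\le Ch^nd(x,x_i)^{2-n},\qquad\sum_{i:\,d(x,x_i)\ge h/2}h^nd(x,x_i)^{2-n}\le C .
\ee
This gives the first assertion of (i) and $1+\sum_iW_i\asymp1+\beta_k$. The two-sided bound on the kernel gives $\mcg(\chi_i^pW_i^p)\asymp W_i$, so $\Psi_k\asymp1+\sum_iW_i$. Finally, $-L\Psi_k\ge c+\beta_k^p$.

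For (ii), there are at most $Ch^{-n}$ points, and
\[
\int\chi_iW_i\le Ch^{n+2},\qquad\int\chi_i^pW_i^p=(\mfa+o(1))\ell_i^{\frac{n-2}2},\qquad\int_{M\setminus B(x_i,R\ell_i)}W_i^p\le CR^{-2}h^n .
\]
The assertions follow from these estimates and \eqref{array}.

For (iii), fix $x$. Boundedly many indices satisfy $d(x,x_i)\le2h$, and each contributes at most $\|\mcg W_i^{p-1}\|_\infty\le C$ to $\mcg\beta_k^{p-1}(x)$. For the other indices, we use
\[
\int_{B(x_i,h)}W_i^{p-1}\le\int_{B(x_i,h)}(1+W_i^p)\le Ch^n
\]
and \eqref{riemann}. The last estimate follows from $\Psi_k^p\le C(1+\sum_j\chi_j^pW_j^p)$ and
\[
\int_MW_i\le Ch^n,\qquad\int_{M\setminus B(x_i,R\ell_i)}W_i^{p+1}\le CR^{-n},\qquad\sum_{j\ne i}\int\chi_j^pW_j^pW_i\le Ch^n,
\]
where the third bound again uses \eqref{riemann}. \qed

\subsection{Proof of Lemma \ref{lem:int}}\label{app2}
Let $\tilde H:=\sum_jU_j\one_{\R^n\setminus B_j^*}$. Since $\bP\in\mck$, we have $\tilde H\le C(\bar\delta/\delta)^{(n-2)/2}H$ and $\bar\delta\le2\delta$. Hence
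\be\label{kato}
\|\mcn\tilde H^{p-1}\|_\infty\le C\bar\delta,\qquad\mu_i\le\bar\delta r_i .
\ee
For $j\ne i$ and $x\in B(\xi_i^*,r_i/2)$, disjointness of the balls gives $U_j(x)\asymp\mu_j^{(n-2)/2}|\xi_i^*-\xi_j^*|^{2-n}$. The standard interaction estimate \cite[Proposition B.2]{FG} reads
\be\label{epsij}
\int U_i^pU_j\asymp(\mu_i\mu_j)^{\frac{n-2}2}|\xi_i^*-\xi_j^*|^{2-n}.
\ee
These two facts give the two comparisons in (i). On $B(\xi_i^*,r_i/2)$, the function $\tilde H=\sigma_i$ is comparable to a constant, so \eqref{kato} gives $\sigma_i^{p-1}r_i^2\le C$ there. Thus $\vep_i\le C(\mu_i/r_i)^{(n-2)/2}\le C\bar\delta^{1/2}$.

Let $\sigma_S:=\sum_{j\in S}U_j$ for a set $S$ of indices. Because the balls are disjoint,
\be\label{split}
\sigma_S^p\le C\sum_{j\in S}U_j^p+C\tilde H^{p-1}\sigma_S .
\ee
The triangle inequality implies
\[
|x-x'|^{2-n}|x'-x''|^{2-n}\le C|x-x''|^{2-n}\big(|x-x'|^{2-n}+|x'-x''|^{2-n}\big).
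\]
Since $\sigma_S=\mcn\sum_{j\in S}U_j^p$, this and \eqref{kato} give $\mcn(\tilde H^{p-1}\sigma_S)\le C\bar\delta\,\sigma_S$. Taking $S=\{j:j\ne i\}$ in \eqref{split}, we obtain $\mcn\sigma_i^p\le C\sigma_i$. Multiplying by $U_i^p$ and integrating proves (ii). Taking all indices, restricting \eqref{split} to $\Omega_R$, and using \eqref{pot} proves (iii). \qed

\end{document}
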